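\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\fre}{{\mathfrak{e}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\wti}{\widetilde}
\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ca}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

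\begin{document}

\title[Nevai's Conjecture for Homogeneous Sets]{Lieb--Thirring Bounds and Nevai's Conjecture for Homogeneous Subsets of $\bbR$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly when Nevai's conjecture holds for a reflectionless Jacobi matrix with homogeneous spectrum, by proving a critical Lieb--Thirring bound with optimal weights. For the Cantor set of positive measure obtained by removing the middle fraction $\epsilon_k$ at step $k$, the conjecture is true if $\sum k\epsilon_k<\infty$ and false otherwise.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $\fre\subset\bbR$ be a compact set whose convex hull, $[e_-,e_+]$, has length $L>0$. Throughout, $\fre$ is \emph{homogeneous} in the sense of Carleson \cite{Car}: for some $\kappa>0$,
\begin{equation}\label{hom}
 |\fre\cap(x-s,x+s)|\ge \kappa s, \qquad x\in\fre,\quad 0<s\le L .
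\end{equation}
Such a set is regular for potential theory. We write $G(z,\zeta)$ for the Green's function of $\Omega=(\bbC\cup\{\infty\})\setminus\fre$, extended by zero to $\fre$, and $\omega_z$ for harmonic measure. We set $G(z)=G(z,\infty)$ and $\rho=\omega_\infty$, the equilibrium measure. The bounded components of $\bbR\setminus\fre$ are the \emph{gaps}, and $\calG$ is the set of gaps. The two unbounded components are the \emph{outer gaps}. Put
\[
 d(x)=\dist(x,\fre), \qquad h_K=\max_{x\in K}G(x)\quad (K\in\calG).
\]
Jones--Marshall \cite{JM} proved that homogeneous sets obey the Parreau--Widom condition, $PW(\fre)\equiv\sum_K h_K<\infty$.

A two-sided Jacobi matrix acts on $\ell^2(\bbZ)$ by
\[
 (Ju)(n)=a_{n-1}u(n-1)+b_nu(n)+a_nu(n+1)
\]
with bounded $a_n>0$ and $b_n\in\bbR$. For such a matrix, $J_0$, with parameters $a_n^0,b_n^0$, let
\[
 R_{nm}(z)=\jap{\delta_n,(J_0-z)^{-1}\delta_m},\qquad R_n=R_{nn}.
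\]
The \emph{isospectral torus}, $\calT_\fre$, consists of those $J_0$ with spectrum $\fre$ which are reflectionless, that is, $\re R_n(x+i0)=0$ for all $n$ and a.e.\ $x\in\fre$. By Sodin--Yuditskii \cite{SY}, every $J_0\in\calT_\fre$ is almost periodic. For $\fre=[-2,2]$, the only element is the free matrix, $a^0_n=1$, $b^0_n=0$.

Fix $J_0\in\calT_\fre$ and let $J_+$ be a Jacobi matrix on $\ell^2(\{1,2,\dots\})$ with
\begin{equation}\label{l1}
 \sum_{n\ge1}\bigl(|a_n-a_n^0|+|b_n-b_n^0|\bigr)<\infty .
\end{equation}
Let $d\mu=f\,dx+d\mu_s$ be its spectral measure for $\delta_1$, and let $\{\lambda_j\}$ be its eigenvalues off $\fre$. The \emph{Szeg\H{o}} and \emph{Blaschke conditions} are, respectively,
\begin{equation}\label{SzBl}
 \int\log f\,d\rho>-\infty, \qquad\qquad \sum_j G(\lambda_j)<\infty .
\end{equation}
Together they give strong asymptotics for the orthogonal polynomials of $\mu$ (Peherstorfer--Yuditskii \cite{PY}). We will use the following link between them; see Alpan--Zinchenko \cite{AZ} for recent results of this type.

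\begin{theorem}[Christiansen \cite{Chr}] \label{TChr}
Let $\fre$ be a regular Parreau--Widom set. Suppose that $J_+$ has essential spectrum $\fre$ and obeys the Blaschke condition. Then the Szeg\H{o} condition holds if and only if $\limsup a_1\cdots a_n/\ca(\fre)^n>0$.
\end{theorem}

We say that \emph{Nevai's conjecture holds for} $J_0$ if \eqref{l1} implies the Szeg\H{o} condition. Nevai \cite{Nev} conjectured this for the free matrix, and Killip--Simon \cite{KS} proved it. Behind it lies the critical Lieb--Thirring bound of Hundertmark--Simon \cite{HS}. Damanik--Killip--Simon \cite{DKS} treated periodic $J_0$ with all gaps open.

To state the finite gap result, call $J$ a \emph{two-sided $\ell^1$ perturbation} of $J_0$ if its parameters are real (we allow $a_n\le0$ here) and
\[
 w_n\equiv|a_{n-1}-a^0_{n-1}|+|b_n-b^0_n|+|a_n-a^0_n|
\]
is summable over $\bbZ$. Sums over $\lambda$ run over the eigenvalues of $J$ off $\fre$, with multiplicity. In particular, $\sum_\lambda G(\lambda)=\tr G(J)$.

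\begin{theorem}[Frank--Simon \cite{FS}] \label{TFS}
If $\fre$ is a finite union of intervals and $J_0\in\calT_\fre$, then $\sum_\lambda d(\lambda)^{1/2}\le C\sum_n w_n$, and Nevai's conjecture holds for $J_0$.
\end{theorem}

For infinitely many gaps, the closest work is that of Christiansen--Zinchenko \cite{CZ}. They proved Lieb--Thirring bounds for a class of sets that includes certain Cantor sets, but with exponents strictly above the critical one. That is not enough for the Blaschke condition. As far as we know, both the critical bound and Nevai's conjecture have remained open for homogeneous sets.

We will see that the answer depends on the weak $L^1(d\rho)$ norms
\begin{equation}\label{Nn}
 N_n=\sup_{s>0}\; s\,\rho\bigl(\{x\in\fre \,:\, |R_n(x+i0)|>s\}\bigr)\in(0,\infty].
\end{equation}
Note that on $\fre$, $|R_n|/\pi$ is the density of the spectral measure of $J_0$ for $\delta_n$. Here is our main result.

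\begin{theorem} \label{TMain}
Let $\fre$ be homogeneous and $J_0\in\calT_\fre$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sup_{n\in\bbZ} N_n<\infty$.
\item There is a $D$ so that $\sum_\lambda G(\lambda)\le D\sum_n w_n$ for all two-sided $\ell^1$ perturbations of $J_0$.
\item Every $J_+$ with \eqref{l1} obeys the Blaschke condition.
\item Nevai's conjecture holds for $J_0$.
\end{enumerate}
If they fail, then some $J_+$ with \eqref{l1} and $a_n\equiv a_n^0$ violates both conditions in \eqref{SzBl}.
\end{theorem}

Most of the work goes into the next bound. It says that, up to a constant, no perturbation is more efficient than those which live on a single site. Let $\Pi_n$ be the projection onto $\delta_n$.

\begin{theorem} \label{TLT}
Let $\fre$ be homogeneous. There is a $C$, depending only on $\fre$, so that for all $J_0\in\calT_\fre$ and all two-sided $\ell^1$ perturbations of $J_0$,
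\begin{equation}\label{LT}
 \sum_\lambda G(\lambda)\le C\sum_{n:\,w_n\ne0} N_nw_n .
\end{equation}
The weights are optimal: $\sup_{v>0}v^{-1}\tr G(J_0+v\Pi_n)\ge N_n/3$ for each $n$.
\end{theorem}

Condition (a) can often be decided from the set alone. For $K\in\calG$, let
\[
 Q_K=\frac1{\dist(K,\{e_-,e_+\})}\prod_{K'\in\calG\setminus\{K\}}\Bigl(1+\frac{|K'|}{\dist(K,K')}\Bigr).
\]
Products of this kind go back to Craig \cite{Craig}.

\begin{theorem} \label{TGeo}
Let $\fre$ be homogeneous.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \textup{(a)} holds for some $J_0\in\calT_\fre$, then $\sum_K h_K^2/|K|<\infty$.
\item If $\sum_K|K|Q_K<\infty$, then \textup{(a)} holds for every $J_0\in\calT_\fre$.
\end{enumerate}
\end{theorem}

For the standard Cantor sets these two conditions coincide. Start with $[0,1]$ and, at step $k\ge1$, remove from each remaining interval the open middle part of relative length $\epsilon_k\in(0,1)$. The limit set has positive measure exactly when $\sum\epsilon_k<\infty$. It then fills a fixed proportion of each interval in the construction, so it is homogeneous.

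\begin{theorem} \label{TCantor}
Let $\fre$ be this Cantor set, with $\sum\epsilon_k<\infty$. If $\sum k\epsilon_k<\infty$, then Nevai's conjecture holds for every $J_0\in\calT_\fre$. If $\sum k\epsilon_k=\infty$, then it fails for every $J_0\in\calT_\fre$.
\end{theorem}

\begin{remarks}
1. So the conjecture is false for homogeneous sets in general. It fails for $\epsilon_k=(k+1)^{-2}$ and holds for $\epsilon_k=(k+1)^{-3}$.

2. Our proofs use \eqref{hom} repeatedly. We make no claim about Parreau--Widom sets that are not homogeneous.
\end{remarks}

The method also gives the critical power of the distance, with a constant that does not depend on the gap.

\begin{theorem} \label{TGap}
In the setting of Theorem \ref{TLT}, for each gap or outer gap, $K$,
\begin{equation}\label{LTgap}
 \sum_{\lambda\in K} d(\lambda)^{1/2}\le C\sum_{n:\,w_n\ne0} w_n\sup_{x\in K}d(x)^{1/2}|R_n(x)| .
\end{equation}
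If $\sum_K(|K|Q_K)^{1/2}<\infty$, then $\sum_\lambda d(\lambda)^{1/2}\le C\sum_n w_n$.
\end{theorem}

\begin{remark}
Both conclusions of Theorem \ref{TFS} therefore hold for the subcritical almost Mathieu operator with Diophantine frequency and any phase. Indeed, it is reflectionless by \cite{BJ} and Kotani theory. Its spectrum is homogeneous, and the gap with label $k$ has $|K_k|\le Ce^{-c|k|}$ \cite{LYZZ}. H\"older continuity of the density of states \cite{AJ} gives $\dist(K_k,K_l)\ge c|k-l|^{-\tau}$ for some $\tau$, where $l=0$ stands for the outer gaps. Hence $\log Q_{K_k}\le C\log^2(2+|k|)$, and the series in Theorems \ref{TGeo}(ii) and \ref{TGap} converge.
\end{remark}

Our starting point is the idea that Christiansen--Simon--Yuditskii--Zinchenko \cite{CSYZ} used for Chebyshev polynomials. In their language, a \emph{gap set}, $S$, is a choice of at most one point from each gap, and its Blaschke product obeys
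\[
 -\log|B_S(z)|=\sum_{y\in S}G(z,y).
\]
They write a polynomial of degree $n$ as a growing term plus a decaying term, and show that these differ from $e^{\pm nG}$, asymptotically, by such a product. With only one point per gap, the error is bounded independently of $n$. We apply this to the resolvent of $J_0$ and to its polynomial solutions, where the Blaschke products are those of Sodin--Yuditskii \cite{SY}. The outcome is that at an energy $x$ in a gap, the resolvent decays on the length scale $1/G(x)$. On shorter scales it has rank two up to a controlled error, at all nearby energies. The eigenvalues of $J_0+v\Pi_n$ also have at most one point per gap, and this is how $N_n$ enters.

We combine this with a partition of $\bbZ$ into intervals that each carry boundedly many eigenvalues, as in Weidl's proof \cite{Wei} of the critical bound for Schr\"odinger operators. Here the partition has to vary with the energy. We keep track of it by a covering argument in phase space, modeled on the mass lemma of Lacey--Thiele \cite{LaTh}.

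Section \ref{s2} contains the potential theory and Section \ref{s3} the resolvent bounds. Section \ref{s4} treats perturbations at one site. We prove Theorem \ref{TLT} and \eqref{LTgap} in Section \ref{s5}, and turn to geometric conditions in Section \ref{s6}. Section \ref{s7} completes the proofs of Theorems \ref{TMain} and \ref{TCantor}.

\section{Green's Functions of Homogeneous Sets} \label{s2}

From now on, $C$ and $c$ are positive constants that depend only on $\fre$. For $x\in\bbR\setminus\fre$, with $d=d(x)$, let
\[
 z_x=x+id,\qquad \Delta(x)=[x-2d,x+2d],\qquad \Delta^*(x)=[x-8d,x+8d].
\]
Let $X=\{x\in\bbR : 0<d(x)\le L\}$. By \eqref{hom},
\begin{equation}\label{dens}
 |\fre\cap\Delta(x)|\ge c\,d(x) \qquad\text{if } 0<d(x)\le 10L .
\end{equation}
We write $D(t,s)$ for an open disk and $\jap{\,\cdot\,}_D$ for the mean over $D$ with respect to area. A Herglotz function is an analytic map of $\bbC_+$ to itself, extended to $\bbC_-$ by reflection. We call it \emph{reflectionless} if it is analytic across $\bbR\setminus\fre$ and its boundary values are purely imaginary a.e.\ on $\fre$.

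\begin{lemma} \label{LMean}
\textup{(i)} Let $x\in\bbR\setminus\fre$ and $D=D(t,s)$, with $t\in\Delta^*(x)$ and $d(x)/2\le s\le d(x)$. Let $F$ be Herglotz, and let $h\ge0$ be harmonic off $\bbR$ with $h(\bar z)=h(z)$. Then
\[
 \jap{|F|}_D\le C|F(z_x)|,\qquad \jap{h}_D\le Ch(z_x).
\]

\textup{(ii)} There is a $\gamma>0$ with the following property. Let $e\in\fre$ and $s\le L$. If $\phi\ge0$ is continuous and subharmonic on $D=D(e,s)$ and vanishes on $\fre\cap D$, then
\[
 \phi(z)\le C(|z-e|/s)^\gamma\jap{\phi}_D,\qquad |z-e|\le s/2 .
\]
\end{lemma}

\begin{proof}
(i) By the Herglotz representation, there are $p\ge0$ and a measure, $m$, with
\begin{gather*}
 F(z)-F(z_x)=(z-z_x)\Bigl(p+\int\frac{dm(u)}{(u-z)(u-z_x)}\Bigr),\\
 \im F(z_x)=d(x)\Bigl(p+\int\frac{dm(u)}{|u-z_x|^2}\Bigr).
\end{gather*}
For real $u$, the mean of $|u-z|^{-1}$ over $z\in D$ is at most $C|u-z_x|^{-1}$. This gives the first bound. For the second, take $\im F=h$ on $\bbC_+$ and $\re F(z_x)=0$.

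(ii) On $D(e,s/2)$, we have $\phi\le4\jap{\phi}_D$. Let $r\le s/2$. By \eqref{hom}, the harmonic measure of $\fre$ in the upper half of $D(e,r)$ is at least $c$ at all points of $D(e+ir/8,r/16)$. For $z\in D(e,r/4)$, the disk $D(z,r/2)$ contains this small disk. So the submean inequality gives $\sup_{D(e,r/4)}\phi\le(1-c)\sup_{D(e,r)}\phi$. Now iterate.
\end{proof}

The function $G$ is subharmonic on $\bbC$, and $G(z_x)$ is comparable to $G(x)$ by Harnack's inequality. So for $x\in X$,
\begin{equation}\label{Gup}
 G(t)\le CG(x),\qquad t\in\Delta^*(x).
\end{equation}
If $t$ lies between $x$ and a point of $\fre$ nearest to $x$, then also
\begin{equation}\label{Ghol}
 G(t)\le C\bigl(d(t)/d(x)\bigr)^\gamma G(x).
\end{equation}

\begin{lemma} \label{LMax}
Let $F$ be a reflectionless Herglotz function. Then
\begin{equation}\label{ptw}
 |F(t)|^{1/2}\le\frac{C}{d(t)}\int_{\fre\cap\Delta(t)}|F(u)|^{1/2}\,du,\qquad 0<d(t)\le10L,
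\end{equation}
and for $x\in X$,
\begin{equation}\label{L1gap}
 \int_{\{0<d(t)\le10L\}}\frac{|F(t)|}{|t-z_x|^2}\,dt\le C\,\frac{\im F(z_x)}{d(x)} .
\end{equation}
\end{lemma}

\begin{proof}
The positive harmonic function $\re\,(i/F)^{1/2}$ is at least $|2F|^{-1/2}$ on $\bbC_+$, and it dominates the Poisson integral of its boundary values. Hence $\int_{\Delta(t)}|F|^{-1/2}\le Cd(t)|F(z_t)|^{-1/2}$. By \eqref{dens} and the Schwarz inequality, $|F(z_t)|^{1/2}$ is bounded by the right side of \eqref{ptw}. Lemma \ref{LMean} gives $|F(t)|\le C|F(z_t)|$, so \eqref{ptw} holds.

For $u\in\Delta(t)$, we have $|u-z_x|\le5|t-z_x|$, because $d(t)\le2|t-z_x|$. Thus $|F(t)|^{1/2}/|t-z_x|$ is at most $C$ times the Hardy--Littlewood maximal function of $\psi(u)=\chi_\fre(u)|F(u)|^{1/2}/|u-z_x|$. Since $|F|=\im F$ on $\fre$, we have $\norm{\psi}_2^2\le\pi\im F(z_x)/d(x)$. The $L^2$ maximal inequality gives \eqref{L1gap}.
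\end{proof}

Bounds like the following are due to Jones--Marshall \cite{JM}. We prove the form that we need.

\begin{proposition} \label{PJM}
For $x\in X$,
\begin{gather}
 \int_{\Delta^*(x)\setminus\fre}|G'(t)|\,dt\le CG(x), \label{carl}\\
 G(z_x,x)+\sum_{K\in\calG}\max_{t\in K}G(z_x,t)\le C, \label{JM}\\
 G(x,\lambda)\le CG(\lambda)/G(x)\qquad\text{if } |\lambda-x|\ge d(x)/2. \label{pole}
\end{gather}
\end{proposition}

\begin{proof}
Write $z=z_x$ and define
\[
 F_\infty(\zeta)=\int\frac{d\rho(u)}{u-\zeta},\qquad
 F_z(\zeta)=(\zeta-z)(\zeta-\bar z)\int\frac{d\omega_z(u)}{u-\zeta}+\zeta-x .
\]
Both are Herglotz, since $F_z$ differs from $\int|u-z|^2(u-\zeta)^{-1}d\omega_z(u)$ by a real constant. We have $G(z,t)=\int\log|t-u|\,d\omega_z(u)-\log|t-z|+G(z)$. So on $\bbR\setminus\fre$,
\[
 G'(t)=-F_\infty(t),\qquad \partial_tG(z,t)=-F_z(t)/|t-z|^2 .
\]
If $\fre$ is a finite union of intervals, the Green's functions vanish along the intervals, so $F_\infty$ and $F_z$ are reflectionless. In general, fill in all but finitely many gaps and pass to the limit. The functions converge locally uniformly, so their boundary arguments converge weak-$*$ in $L^\infty$. The limiting argument is therefore $\pi/2$ a.e.\ on $\fre$.

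Now apply \eqref{L1gap}. For \eqref{carl}, use that $G$ is positive and harmonic on $\bbC_+$, so $d(x)\im F_\infty(z)\le d(x)|\nabla G(z)|\le G(z)\le CG(x)$. For \eqref{JM}, use that $F_z(z)=id(x)$ and that $G(z,\cdot)$ vanishes on $\fre$.

By \eqref{JM} and Harnack's inequality, $G(x,\zeta)\le C\le 3CG(\zeta)/G(x)$ on the circle $|\zeta-x|=d(x)/2$. The maximum principle outside this circle gives \eqref{pole}.
\end{proof}

\section{Blaschke Products Control the Resolvent} \label{s3}

For homogeneous sets, $\omega_z$ is absolutely continuous \cite{SY}. We need the theorem of Sodin--Yuditskii that Herglotz functions have no singular inner factor in $\Omega$ (\cite[Theorem D]{SY}; see also \cite{Chr}), in the following form.

\begin{theorem}[Sodin--Yuditskii] \label{TSY}
Let $F$ or $-F$ be a Herglotz function which is meromorphic on $\Omega$, with at most one pole in each gap. Then $\log|F|\in L^1(d\omega_z)$ and
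\begin{equation}\label{PJ}
 \log|F(z)|=\int\log|F|\,d\omega_z-\sum_{F(\zeta)=0}G(z,\zeta)+\sum_{F(\zeta)=\infty}G(z,\zeta),
\end{equation}
where the sums run over $\zeta\in\Omega$ and converge.
\end{theorem}

Fix $J_0\in\calT_\fre$. For $z\in\bbC\setminus\fre$, let $u_\pm$ be nonzero solutions of $J_0u=zu$ that are $\ell^2$ at $\pm\infty$. Normalize them by $a_n^0\bigl(u_-(n)u_+(n+1)-u_-(n+1)u_+(n)\bigr)=1$. For $n\le m$, we have $R_{nm}=u_-(n)u_+(m)$, and we set
\begin{equation}\label{U}
 \wti R_{nm}=u_+(n)u_-(m),\qquad U_{nm}=\wti R_{nm}-R_{nm}.
\end{equation}
As a function of $m$, $U_{nm}$ is the solution with $U_{nn}=0$ and $U_{n,n+1}=-1/a^0_n$. So it is a polynomial in $z$, and $\wti R_{nm}$ is analytic off $\fre$. Formula \eqref{U} is our splitting of a polynomial into a growing and a decaying term.

The function $R_n$ has positive derivative on each gap and does not vanish on the outer gaps. So its zeros in $\bbC\setminus\fre$ are simple and form a gap set, $S_n$. Let $\Sigma_n=-\log|B_{S_n}|$. By \eqref{JM},
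\begin{equation}\label{Sig}
 \Sigma_n(z_x)\le C,\qquad x\in X,\quad n\in\bbZ .
\end{equation}

\begin{proposition} \label{PBl}
For $n\le m$ and $z\notin\bbR$,
\begin{equation}\label{Bl}
 \Bigl|\,\log\bigl|R_{nm}(z)/\wti R_{nm}(z)\bigr|+2(m-n)G(z)\Bigr|\le\Sigma_n(z)+\Sigma_m(z).
\end{equation}
\end{proposition}

\begin{proof}
Let $M_k^\pm=u_\pm(k+1)/u_\pm(k)$. Then $-M_k^+$ and $M_k^-$ are Herglotz, and their sum is $-1/(a_k^0R_k)$. So their finite poles lie in $S_k$. Being reflectionless is equivalent to $M_k^+=\overline{M_k^-}$ a.e.\ on $\fre$ (see \cite[Section 7.4]{Sim}). Thus
\[
 \Phi\equiv\prod_{k=n}^{m-1}\frac{M_k^+}{M_k^-}=\frac{R_{nm}}{\wti R_{nm}}=\frac{R_{nm}^2}{R_nR_m}=\frac{R_nR_m}{\wti R_{nm}^2}
\]
obeys \eqref{PJ}, and the integral there vanishes. The last two expressions show that the finite zeros and poles of $\Phi$ are, with multiplicity, among the zeros of $R_nR_m$. At infinity, $\Phi(z)\sim(a^0_n\cdots a^0_{m-1})^2z^{-2(m-n)}$. This proves \eqref{Bl}.
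\end{proof}

Letting $z\to\infty$ in \eqref{Bl}, we recover the known bound
\begin{equation}\label{prod}
 e^{-PW(\fre)}\le a^0_n\cdots a^0_{m-1}/\ca(\fre)^{m-n}\le e^{PW(\fre)} .
\end{equation}
For $x\in X$, put $r_n(x)=|R_n(z_x)|$.

\begin{proposition} \label{PKer}
Let $x\in X$ and $n\le m$. If $t$ is real and $|t-x|\le d(x)/2$, then
\begin{equation}\label{decay}
 |R_{nm}(t)|\le C\sqrt{r_n(x)r_m(x)}\;e^{-(m-n)G(x)/3}.
\end{equation}
If $t\in\Delta^*(x)$ and $(m-n)G(x)\le1$, then
\begin{equation}\label{short}
 |U_{nm}(t)|\le C\sqrt{r_n(x)r_m(x)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $H=\frac12(\log|R_n|+\log|R_m|+\Sigma_n+\Sigma_m)$. Since $R_{nm}\wti R_{nm}=R_nR_m$, \eqref{Bl} shows that off $\bbR$,
\[
 \log|R_{nm}|\le H-(m-n)G,\qquad \log|U_{nm}|\le \log 2+H+(m-n)G .
\]
Let $D=D(t,d(x)/2)$. Jensen's inequality, Lemma \ref{LMean} and \eqref{Sig} give
\[
 \jap{H}_D\le C+\tfrac12\log\bigl(r_n(x)r_m(x)\bigr).
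\]
In the first case, $D\subset\Omega$, so $\log|R_{nm}|$ is subharmonic on $D$, and $\jap{G}_D=G(t)\ge G(x)/3$ by Harnack's inequality. In the second case, $\log|U_{nm}|$ is subharmonic on $\bbC$, and $\jap{G}_D\le CG(x)$. In both cases, the submean inequality finishes the proof.
\end{proof}

\section{Perturbations at a Single Site} \label{s4}

For real $v\ne0$, the eigenvalues of $J_0+v\Pi_n$ off $\fre$ are the zeros of $1+vR_n$. Call this set $\Lambda_n(v)$. It has at most one point in each gap or outer gap.

\begin{lemma} \label{LSum}
For real $v\ne 0$,
\begin{equation}\label{sumrule}
 \sum_{\lambda\in\Lambda_n(v)}G(\lambda)=\frac12\int\log\bigl(1+v^2|R_n|^2\bigr)\,d\rho ,
\end{equation}
and therefore
\begin{equation}\label{twosided}
 \tfrac13\,\rho\bigl(\{|R_n|>1/|v|\}\bigr)\le\tr G(J_0+v\Pi_n)\le\tfrac\pi2N_n|v| .
\end{equation}
\end{lemma}

\begin{proof}
Take $F=1+vR_n$ and $z=\infty$ in \eqref{PJ}, and recall that $R_n$ is imaginary on $\fre$. This gives \eqref{sumrule}. The lower bound holds since $\frac12\log2>\frac13$. For the upper bound, write the right side of \eqref{sumrule} as $\int_0^\infty v^2s(1+v^2s^2)^{-1}\rho(\{|R_n|>s\})\,ds$.
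\end{proof}

This proves the last assertion of Theorem \ref{TLT}. Our next goal is to show that these eigenvalues control the size of $R_n$ locally.

Define the \emph{root} of a gap to be its midpoint, and the root of an outer gap to be its point with $d=L$. The \emph{nodes} of a gap or outer gap with root $x^0$ are its points, $x$, with $d(x)=2^{-j}d(x^0)$ for some $j=0,1,\dots$. For any node $x$, we denote the corresponding root by $x^0$. Every $t\in X$ is within $d(x)/2$ of some node $x$. The intervals $(x-d(x)/4,x+d(x)/4)$ about distinct nodes are disjoint.

\begin{proposition} \label{PLoc}
If $N_n<\infty$, there is a measure, $\sigma_n$, on $\bbR$ of total mass at most $\pi N_n$, so that for every node $x$,
\begin{equation}\label{loc}
 r_n(x)\le C\,\frac{\sigma_n(\Delta(x))}{G(x)}+C\,\frac{\sigma_n(\Delta(x^0))}{G(x^0)} .
\end{equation}
\end{proposition}

\begin{proof}
We drop the subscript $n$. For $v>0$, let
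\[
 \sigma^{(v)}=v^{-1}\sum_{\lambda\in\Lambda(v)\cup\Lambda(-v)}G(\lambda)\,\delta_\lambda .
\]
This measure lives within distance $v$ of $\fre$, and by \eqref{twosided} its mass is at most $\pi N$. Let $\sigma$ be a weak limit along some sequence $v\downarrow0$. Fix a node, $x$, and write $d=d(x)$ and $r=r(x)$.

\emph{Step 1.} The argument of $R(z_x)$ is the Poisson integral of a function with values in $[0,\pi]$ which equals $\pi/2$ on $\fre$. By \eqref{dens}, it lies in $[c,\pi-c]$, so $r\le C\im R(z_x)$. Compare the kernels $d/((u-x)^2+d^2)$ and $d/((u-x)^2-d^2/4)$ in the spectral representation of $R$. We get
\begin{equation}\label{incr}
 r\le C\bigl(R(x+d/2)-R(x-d/2)\bigr).
\end{equation}
Hence, for a constant $c_1>0$, at least one of the following holds:
\[
 (+)\quad R(x+d/2)\ge c_1r,\qquad\qquad (-)\quad R(x-d/2)\le-c_1r .
\]

\emph{Step 2.} We claim that if $(\pm)$ holds and $x\pm d\in\fre$, with the same sign, then
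\begin{equation}\label{claim}
 rG(x)\le C\sigma(\Delta(x)).
\end{equation}
The two signs are symmetric, so take $(+)$. Let $e=x+d$ and $D=D(e,d)$. Note that $D\cap\bbR\subset\Delta(x)$. The function $F_v=-v^{-1}\log(1-vR)$ is Herglotz and tends to $R$ as $v\downarrow0$. Since $|1-vR|\ge1$ on $\fre$, \eqref{PJ} gives
\[
 \re F_v\le v^{-1}\sum_{\lambda\in\Lambda(-v)}G(\cdot,\lambda)=h_1+h_2 ,
\]
where $h_1$ collects the terms with $\lambda\in\Delta(x)$ and $h_2$ collects the rest.

The terms of $h_2$ are nonnegative, continuous and subharmonic on $D$, and vanish on $\fre$. Their sum converges in $L^1(D)$ by Lemma \ref{LMean}(i), and hence locally uniformly on $D$. So $h_2$ is continuous on $D$ and vanishes on $\fre$. The function $\re F_v-h_1$ is harmonic on $D\setminus\fre$, because the logarithmic singularities cancel, and it is at most $h_2$. It follows that $\phi=\max(\re F_v-h_1,0)$, extended by zero to $\fre$, is continuous and subharmonic on $D$. For small $v$,
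\[
 \jap{\phi}_D\le\jap{|F_v|}_D\le C|F_v(z_x)|\le Cr .
\]
By Lemma \ref{LMean}(ii), there is an $\eta\in(0,1/2)$, depending only on $\fre$, so that $\phi(y)\le c_1r/4$ at $y=e-\eta d$.

On the other hand, $R$ is increasing, so $\re F_v(y)\to R(y)\ge c_1r$. Therefore $h_1(y)\ge c_1r/2$ for small $v$. For small $v$, no point of $\Lambda(-v)$ is within $d(y)/2$ of $y$. So \eqref{pole} gives $h_1(y)\le C\sigma^{(v)}(\Delta(x))/G(y)$. By Harnack's inequality, $G(y)\ge\eta G(x)/2$. Since $\Delta(x)$ is closed, \eqref{claim} follows in the limit.

\emph{Step 3.} If $x$ is the midpoint of a gap, then both $x\pm d$ lie in $\fre$, so \eqref{claim} holds. If $x>e_+$, then $R<0$ near $x$, which forces $(-)$, and again \eqref{claim} holds. The case $x<e_-$ is similar.

Any other node lies in the right or left half of a gap, say the right half. If $(+)$ holds, we have \eqref{claim}. If $(-)$ holds, then $x^0\le x-d/2$, and monotonicity gives $c_1r\le|R(x^0)|\le Cr(x^0)$. Now apply \eqref{claim} at $x^0$.
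\end{proof}

At the root $x=e_++L$, we have $r_n(x)\ge1/(5L)$. So \eqref{loc} also shows that
\begin{equation}\label{Nlow}
 N_n\ge c .
\end{equation}

\section{Counting Eigenvalues by Tiles} \label{s5}

In this section, we prove \eqref{LT} and \eqref{LTgap}. Their left sides are lower semicontinuous under norm convergence. So we may assume that $w$ has finite support and that the right sides are finite.

Let $W$ be the diagonal matrix with entries $w_n$. As in \cite{HS}, we use that $-W\le J-J_0\le W$. For $t\in\bbR\setminus\fre$, let $\nu(t)$ be the number of eigenvalues of modulus at least one of the Birman--Schwinger operator
\[
 \Gamma(t)=W^{1/2}(J_0-t)^{-1}W^{1/2}.
\]

\begin{lemma} \label{LBS}
Let $K$ be a gap or outer gap, and let $g=G$ or $g=d^{1/2}$. Then
\begin{equation}\label{BS}
 \sum_{\lambda\in K}g(\lambda)\le\int_K\nu(t)|g'(t)|\,dt .
\end{equation}
\end{lemma}

\begin{proof}
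We use standard facts about Krein's spectral shift function (see \cite{BY}). Let $\xi$ be the spectral shift of the pair $J,J_0$. By monotonicity, it lies between the spectral shifts, $\xi_\pm$, of the pairs $J_0\pm W,J_0$. For a.e.\ $t\notin\fre$, $|\xi_\pm(t)|$ is the number of eigenvalues of $\mp\Gamma(t)$ larger than one. Hence $|\xi|\le\nu$ a.e.\ off $\fre$.

Outside a null set of endpoints, the number of eigenvalues of $J$ in $(t_1,t_2)\subset K$ is $|\xi(t_1)-\xi(t_2)|\le\nu(t_1)+\nu(t_2)$. Also, $\xi=0$ near $\pm\infty$. Apply this to the interval $\{t\in K: g(t)>y\}$ and integrate over $y>0$.
\end{proof}

For each node $x$, divide $\bbZ$ into consecutive intervals of $\ell(x)=\lceil1/G(x)\rceil$ points. We call these the \emph{windows} of $x$. We have $1\le\ell(x)G(x)\le C$, and $|n-m|G(x)\le1$ if $n$ and $m$ lie in one window. A \emph{tile} is a pair $(I,x)$, where $x$ is a node and $I$ is one of its windows. For $A\subset\bbZ$, define the \emph{mass}
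\[
 M(A,x)=\sum_{n\in A}w_nr_n(x).
\]
A tile is \emph{heavy} if $M(I,x)\ge\theta$, and \emph{light} otherwise. The constant $\theta>0$ depends only on $\fre$ and is chosen in the next proof.

Let $\calH_n$ be the set of nodes whose window containing $n$ gives a heavy tile. Let $\calA_n$ be the set of $x\in\calH_n$ for which there is no $x'\in\calH_n$ with
\begin{equation}\label{dom}
 d(x')\ge2d(x)\quad\text{and}\quad\Delta^*(x')\supset\Delta^*(x).
\end{equation}
For $t\in X$, let $\calP(t)$ be the set of heavy tiles $(I,x)$ with $t\in\Delta^*(x)$. This set is finite, since such nodes have $d(x)\ge d(t)/9$ and $w$ has finite support.

\begin{proposition} \label{PRank}
If $\theta$ is small enough, then for all $t\in X$,
\begin{equation}\label{rank}
 \nu(t)\le C\,\#\calP(t)+C\sum_nw_n\sum_{x\in\calA_n:\ t\in\Delta^*(x)}r_n(x).
\end{equation}
\end{proposition}

\begin{proof}
Cut $\bbZ$ at both ends of the window of each tile in $\calP(t)$. Each of these windows then either contains or misses each resulting interval. Call an interval \emph{free} if all of them miss it.

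Let $A$ be an interval that is not free. Among the tiles $(I,x)\in\calP(t)$ with $I\supset A$, pick one with $d(x)$ largest, and call its node $x_A$. Then $x_A\in\calA_n$ for every $n\in A$. For otherwise, a node as in \eqref{dom} would give a tile in $\calP(t)$ with larger $d$ whose window contains $n$, and hence contains $A$.

Now move through $A$ from left to right, adding up the numbers $w_nr_n(x_A)$. Whenever the sum reaches $\theta$, cut on both sides of the current site and start a new sum. This makes at most $2M(A,x_A)/\theta$ cuts. It divides $A$ into pieces, $A'$, each of which is a single site or has $M(A',x_A)<\theta$.

Let $q$ be the total number of cuts. It is bounded by the right side of \eqref{rank}, so it suffices to prove that $\nu(t)\le4q$. Split $\Gamma(t)$ into blocks according to the final partition. There are three contributions.

(1) Since $R_{nm}=u_-(n)u_+(m)$ for $n\le m$, the part of each block row to the right of the diagonal block has rank at most one. So the off-diagonal blocks together have rank at most $2q$.

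(2) Let $A$ be free, and pick a node, $x$, with $|t-x|\le d(x)/2$. All windows of $x$ that meet $A$ are light. By \eqref{decay} and the Schur test with the vector $(w_nr_n(x))^{1/2}$, the diagonal block for $A$ has norm at most
\[
 C\sup_n\sum_{m\in A}w_mr_m(x)e^{-|n-m|G(x)/3}\le C\theta .
\]

(3) There are at most $q$ other diagonal blocks. A single site gives rank at most one. On a piece $A'\subset A$ with $M(A',x_A)<\theta$, write
\[
 R_{nm}=\tfrac12\bigl(u_-(n)u_+(m)+u_+(n)u_-(m)\bigr)-\tfrac12U_{\min(n,m),\max(n,m)} .
\]
The first term has rank at most two. Since $A'$ lies in a window of $x_A$ and $t\in\Delta^*(x_A)$, \eqref{short} applies to the second. Its contribution to $\Gamma(t)$ has Hilbert--Schmidt norm at most $CM(A',x_A)\le C\theta$.

Choose $\theta$ so that $C\theta\le1/2$ in (2) and (3). Then $\Gamma(t)$ is the sum of an operator of rank at most $4q$ and a block diagonal operator of norm at most $1/2$. Hence $\nu(t)\le4q$.
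\end{proof}

To count heavy tiles, we need two facts about nodes. If $Y$ is a set of nodes in one gap or outer gap, then \eqref{Ghol} gives
\begin{equation}\label{geo}
 \sum_{y\in Y}G(y)\le C\sup_{y\in Y}G(y).
\end{equation}
For $x\in X$, each component of $\Delta^*(x)\setminus\fre$ has an endpoint in $\fre$. So \eqref{geo} and \eqref{carl} give
\begin{equation}\label{nodecarl}
 \sum_{\text{nodes } y\in\Delta^*(x)}G(y)\le CG(x).
\end{equation}

\begin{proposition} \label{PHeavy}
We have
\begin{equation}\label{heavy}
 \sum_{(I,x)\ \mathrm{heavy}}G(x)\le C\sum_nw_nN_n .
\end{equation}
\end{proposition}

\begin{proof}
The measure $\tau=\sum_nw_n\,\delta_n\otimes\sigma_n$ on $\bbZ\times\bbR$ has mass at most $\pi\sum w_nN_n$. By \eqref{loc}, we can assign to each heavy tile $(I,x)$ an \emph{anchor}, $\hat x\in\{x,x^0\}$, with
\begin{equation}\label{anchor}
 \tau\bigl(I\times\Delta(\hat x)\bigr)\ge cG(\hat x).
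\end{equation}
Since $G$ is concave on gaps and monotone on outer gaps, $G(x)\le2G(\hat x)$. Say that the tile has \emph{class} $k\ge0$ if $2^{-k}<G(x)/G(\hat x)\le2^{1-k}$.

Take any finite set of heavy tiles of class $k$, and go through it in order of decreasing $d(\hat x)$. Keep a tile if its rectangle, $I\times\Delta(\hat x)$, misses the rectangles of all tiles kept so far. Then each tile $(I,x)$ can be charged to a kept tile $(I',x')$ with
\[
 I\cap I'\ne\emptyset,\qquad |\hat x-\hat x'|\le4d(\hat x').
\]
By \eqref{Gup}, $G(\hat x)\le CG(\hat x')$. The two tiles have the same class, so $G(x)\le CG(x')$, and thus $\ell(x')\le C\ell(x)$. Hence, for a given $x$, at most $C$ windows $I$ are charged to $(I',x')$.

For a given anchor, $\hat x$, the possible nodes $x$ lie in one gap or outer gap. By \eqref{geo}, their values $G(x)$ sum to at most $C2^{-k}G(\hat x)$. Using \eqref{nodecarl} and \eqref{anchor}, we see that the tiles charged to $(I',x')$ contribute at most
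\[
 C2^{-k}\sum_{\text{nodes } y\in\Delta^*(\hat x')}G(y)\le C2^{-k}G(\hat x')\le C2^{-k}\tau\bigl(I'\times\Delta(\hat x')\bigr).
\]
The kept rectangles are disjoint. Summing over them, and then over $k$, gives \eqref{heavy}.
\end{proof}

\begin{proposition} \label{PTop}
We have
\begin{equation}\label{top}
 \sum_nw_n\sum_{x\in\calA_n}G(x)r_n(x)\le C\sum_nw_nN_n .
\end{equation}
\end{proposition}

\begin{proof}
We first treat the roots. If $\Delta(x)$ meets $\Delta(x')$ and $d(x')\ge2d(x)$, then $|x-x'|\le3d(x')$, so \eqref{dom} holds. Thus two nodes of $\calA_n$ whose intervals $\Delta$ meet have values of $d$ within a factor of two. Since the nodes are separated, each point lies in $\Delta(x)$ for at most $C$ nodes $x\in\calA_n$. For a root, \eqref{loc} says that $G(x)r_n(x)\le C\sigma_n(\Delta(x))$. So the roots contribute at most $CN_n$ to the inner sum.

If $x$ is not a root, let $x'$ be the adjacent node with $d(x')=2d(x)$. Then \eqref{dom} holds, so $x\in\calA_n$ implies $x'\notin\calH_n$. By Harnack's inequality, $\ell(x)$ and $\ell(x')$ are comparable. By the Schwarz--Pick lemma, $r_n(x)\le Cr_n(x')$. So for a heavy tile $(I,x)$, the set $A=\{n\in I: x\in\calA_n\}$ is covered by at most $C$ light windows of $x'$, and $M(A,x)\le C$. The nodes that are not roots therefore contribute at most $C$ times the left side of \eqref{heavy}.
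\end{proof}

\begin{proof}[Proof of Theorem \ref{TLT}]
Multiply \eqref{rank} by $|G'(t)|$ and integrate over $X$. By \eqref{carl}, the result is at most $C$ times the sum of the left sides of \eqref{heavy} and \eqref{top}. So it is at most $C\sum w_nN_n$.

When $d(t)>L$, we bound $\nu(t)$ by the trace norm of $\Gamma(t)$, which is at most $\sum w_n/d(t)$. Since $|G'(t)|\le1/d(t)$, this region contributes at most $C\sum w_n$. Now \eqref{LT} follows from \eqref{BS} and \eqref{Nlow}. Optimality was shown in Lemma \ref{LSum}.
\end{proof}

\begin{proof}[Proof of \eqref{LTgap}]
Let $g=d^{1/2}$ and $p_n=\sup_Kg|R_n|$. Define tiles, $\calA_n$ and $\calP(t)$ using only the nodes of $K$. The proof of Proposition \ref{PRank} is unchanged for $t\in K\cap X$. For a node $x$ of $K$,
\[
 \int_{\Delta^*(x)\cap K}|g'|\,dt+\sum_{\text{nodes }y\in\Delta^*(x)\cap K}g(y)\le Cg(x).
\]
This replaces \eqref{carl} and \eqref{nodecarl}. Let $\sigma_n$ now put mass $p_n$ at each finite endpoint of $K$. By \eqref{incr}, which does not require $N_n<\infty$, we have $g(x)r_n(x)\le C\sigma_n(\Delta(x))$. This replaces \eqref{loc}.

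In the proof of Proposition \ref{PHeavy}, we can thus take $\hat x=x$ for every tile, and \eqref{anchor} becomes $\tau(I\times\Delta(x))\ge cg(x)$. There is only one class, and $\ell(x')\le C\ell(x)$ still follows from \eqref{Gup}. This gives \eqref{heavy}, and then \eqref{top}, with $g$ and $p_n$ in place of $G$ and $N_n$. Integrating \eqref{rank} against $|g'|$ takes care of $K\cap X$. If $K$ is an outer gap, the region $d>L$ contributes at most $C\sum w_n$, and $p_n\ge c$. Now apply \eqref{BS}.
\end{proof}

\section{Geometric Conditions and Cantor Sets} \label{s6}

\begin{proof}[Proof of Theorem \ref{TGeo}]
(i) By Theorem \ref{TLT}, condition (b) of Theorem \ref{TMain} holds with some $D$. Apply it to $J=J_0+v(\Pi_1+\dots+\Pi_m)$ with $v>0$. By \eqref{prod}, the half-line restriction of $J_0$ is regular in the sense of Stahl--Totik \cite{ST}, so its density of states is $\rho$. Approximating $G$ uniformly by polynomials, we find that as $m\to\infty$,
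\[
 Dvm\ge\sum_{n=1}^m\jap{\delta_n,G(J)\delta_n}=m\int G(t+v)\,d\rho(t)+o(m).
\]
Thus
\begin{equation}\label{semi}
 \int G(t+v)\,d\rho(t)\le Dv .
\end{equation}

Let $K=(\alpha,\beta)$ be a gap and $0<s\le|K|/4$. Apply Harnack's inequality in the simply connected domain $\bbC_+\cup K\cup\bbC_-$. Since $G\ge h_K/2$ at the midpoint of $K$, we get
\[
 G(\alpha+s)\ge\tfrac12h_K(s/|K|)^{1/2}.
\]
Next, \eqref{ptw} for $F_\infty$ and the Schwarz inequality give $|G'(t)|\le C\rho(\Delta(t))/d(t)$. By \eqref{Ghol}, there is a constant $\eta>0$ with $G(\alpha+\eta s)\le\frac12G(\alpha+s)$. Integrating from $\alpha+\eta s$ to $\alpha+s$, we obtain
\[
 \rho([\alpha-s,\alpha])\ge cG(\alpha+s).
\]
So for small $v$, the interval $[\alpha-v/2,\alpha]$ contributes at least $cvh_K^2/|K|$ to \eqref{semi}. For finitely many gaps and small $v$, these intervals are disjoint. Hence $\sum h_K^2/|K|\le CD$.

(ii) Let $F$ be $R_n$ or $F_\infty$. By the exponential Herglotz representation, there are points $y_K\in\overline K$ so that for $x\in\bbR\setminus\fre$,
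\begin{equation}\label{prodform}
 |F(x)|=\frac1{\sqrt{|x-e_-||x-e_+|}}\prod_{K=(\alpha,\beta)\in\calG}\frac{|x-y_K|}{\sqrt{|x-\alpha||x-\beta|}} .
\end{equation}
If $x\notin K'$, the factor for $K'$ is at most $(1+|K'|/\dist(x,K'))^{1/2}$. So on a gap $K$,
\begin{equation}\label{craig}
 |R_n|+|G'|\le C(|K|Q_K/d)^{1/2},\qquad G\le C(|K|Q_Kd)^{1/2}.
\end{equation}
The hypothesis implies that $\sum|K|/\dist(K,\{e_-,e_+\})<\infty$. So \eqref{craig} also holds on the outer gaps, with $1$ in place of $|K|Q_K$. At $\lambda\in\Lambda_n(v)$, we have $|vR_n(\lambda)|=1$. Therefore
\[
 |v|^{-1}\tr G(J_0+v\Pi_n)=\sum_{\lambda\in\Lambda_n(v)}G(\lambda)|R_n(\lambda)|\le C+C\sum_K|K|Q_K .
\]
By \eqref{twosided}, $\sup N_n<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TGap}]
We proved \eqref{LTgap} in Section \ref{s5}. For the last assertion, insert \eqref{craig} and sum over the gaps and outer gaps.
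\end{proof}

\begin{proposition} \label{PCantor}
Let $\fre$ be the Cantor set of Theorem \ref{TCantor}. If $\sum k\epsilon_k=\infty$, then $\sum h_K^2/|K|=\infty$. If $\sum k\epsilon_k<\infty$, then $\sum|K|Q_K<\infty$.
\end{proposition}

\begin{proof}
The intervals left after step $k$ have length $l_k$, with $c2^{-k}\le l_k\le2^{-k}$. Step $k$ creates $2^{k-1}$ gaps, each of length $\epsilon_kl_{k-1}$.

Let $K=(\alpha,\beta)$ be a gap, and let $G_1\le G$ be the Green's function of $[0,1]\setminus K$. By \eqref{prodform} for that set, $|G_1'(x)|\ge2|x-y_K|/(|K|\sqrt\beta)$ on $K$. Integrating over $K$ gives $h_K\ge|K|/(4\sqrt\beta)$. The $j$th gap from the left at step $k$ has $\beta\le4j2^{-k}$. So step $k$ contributes at least $c\epsilon_k\sum_{j\le2^{k-1}}j^{-1}\ge ck\epsilon_k$ to $\sum h_K^2/|K|$. This proves the first claim.

Now suppose that $\sum k\epsilon_k<\infty$, and let $K$ be created at step $k$. For $i<k$, let $K_i$ be the gap removed at step $i$ from the interval containing $K$. For any $i\ge1$, consider the gaps of step $i$ other than $K$ and $K_i$. Each is flanked by two intervals of length $l_i$ that miss $K$. So the $j$th of them on either side of $K$ is at distance at least $jl_i$ from $K$. Together they contribute a factor of at most $e^{Ci\epsilon_i}$ to $Q_K$, and the product of these factors over $i$ is finite. Thus
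\[
 Q_K\le\frac C{\dist(K,\{0,1\})}\prod_{i<k}\Bigl(1+\frac{\epsilon_il_{i-1}}{\dist(K,K_i)}\Bigr).
\]

Let $k\ge2$. Code $K$ by the word of length $k-1$ whose $i$th letter says on which side of $K_i$ it lies. Let the maximal runs of equal letters end at positions $i_1<\dots<i_s=k-1$. Then $\dist(K,\{0,1\})\ge l_{i_1+1}$, and $\dist(K,K_{i_j})\ge l_{i_{j+1}+1}$ for $j<s$. For all other $i<k$, $\dist(K,K_i)\ge l_{i+1}$. Hence, for a constant $C_1$,
\[
 |K|Q_K\le C\epsilon_k\prod_{j=1}^{s-1}\bigl(2^{i_j-i_{j+1}}+C_1\epsilon_{i_j}\bigr).
\]
Let $Z_m$ be the sum of this product over all sequences $1\le i_1<\dots<i_s=m$. Then
\[
 Z_m=Y_m+\sum_{i<m}2^{i-m}Z_i,\qquad Y_m\equiv1+C_1\sum_{i<m}\epsilon_iZ_i .
\]
Since $Y_m$ increases, induction gives $Z_m\le mY_m$. So $Y_{m+1}\le(1+C_1m\epsilon_m)Y_m$. Thus $Y_m$ is bounded, and $Z_m\le Cm$. Each sequence comes from two words, so step $k$ contributes at most $Ck\epsilon_k$ to $\sum|K|Q_K$.
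\end{proof}

\section{Proof of the Main Theorem} \label{s7}

We first check that the two conditions in \eqref{SzBl} stand or fall together. For the free matrix, this is due to Simon--Zlato\v{s} \cite{SZ}.

\begin{proposition} \label{PEq}
If $J_+$ obeys \eqref{l1}, then it obeys the Szeg\H{o} condition if and only if it obeys the Blaschke condition.
\end{proposition}

\begin{proof}
The essential spectrum of $J_+$ is $\fre$. By \eqref{prod}, $\inf a_n^0>0$. So by \eqref{prod} and \eqref{l1}, $a_1\cdots a_n/\ca(\fre)^n$ is bounded above and away from zero. By Theorem \ref{TChr}, the Blaschke condition implies the Szeg\H{o} condition.

Conversely, assume the Szeg\H{o} condition. Let $\rho'=d\rho/dx$. Theorem \ref{TSY} for $F_\infty$ shows that $\log\rho'\in L^1(d\rho)$. Let $P_n$ be the monic orthogonal polynomials of $\mu$, so that $\norm{P_n}_{L^2(\mu)}=a_1\cdots a_n$. We have
\[
 \int\log|P_n|\,d\rho=n\log\ca(\fre)+\sum_{P_n(y)=0}G(y).
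\]
Applying Jensen's inequality to $\norm{P_n}^2\ge\int|P_n|^2(f/\rho')\,d\rho$, we get
\[
 \sum_{P_n(y)=0}G(y)\le\log\frac{a_1\cdots a_n}{\ca(\fre)^n}-\frac12\int\log\frac f{\rho'}\,d\rho .
\]
The right side is bounded in $n$. Each $\lambda_j$ is a limit of zeros of $P_n$, so $\sum G(\lambda_j)<\infty$.
\end{proof}

\begin{proposition} \label{PSparse}
If $\sup N_n=\infty$, there is a $J_+$ with \eqref{l1} and $a_n\equiv a_n^0$ for which $\tr G(J_+)=\infty$.
\end{proposition}

\begin{proof}
For each $k\ge1$, choose $m_k\in\bbZ$ and $s_k>0$ with $s_k\rho(\{|R_{m_k}|>s_k\})>4^k$. Then $v_k\equiv1/s_k<4^{-k}$. Let $J_k=J_0+v_k\Pi_{m_k}$. By \eqref{twosided}, there is a finite interval $I_k\ni m_k$ with
\begin{equation}\label{piece}
 \sum_{n\in I_k}\jap{\delta_n,G(J_k)\delta_n}>4^kv_k/3 .
\end{equation}
Approximate $G$ uniformly by polynomials on $[-\norm{J_0}-1,\norm{J_0}+1]$. We find a finite interval $I_k'\supset I_k$ and an $\eta_k>0$ with the following property. Inequality \eqref{piece} persists for every Jacobi matrix of norm at most $\norm{J_0}+1$ whose parameters on $I_k'$ are within $\eta_k$ of those of $J_k$.

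By almost periodicity, there are arbitrarily large $p$ for which the parameters of $J_0$ on $I_k'+p$ are within $\eta_k$ of those on $I_k'$. For each $k$, pick $\lceil2^{-k}/v_k\rceil$ such shifts. Do this so that all the intervals $I'_k+p$, over all $k$, are disjoint subsets of $\{1,2,\dots\}$. For each shift, add $v_k$ to $b^0_{m_k+p}$, and let $J_+$ be the resulting half-line matrix.

The sum in \eqref{l1} is at most $\sum(2^{-k}+4^{-k})$. Since $G(J_+)\ge0$, the intervals chosen for a given $k$ show that $\tr G(J_+)\ge2^k/3$. This holds for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMain}]
Theorem \ref{TLT} shows that (a) implies (b). Assume (b), and let $J_+$ obey \eqref{l1}. Let $J_-$ be the restriction of $J_0$ to $\{n\le0\}$. Then $J_-\oplus J_+$ is a two-sided $\ell^1$ perturbation of $J_0$, with $a_0=0$. So $\tr G(J_+)<\infty$, which is (c).

By Proposition \ref{PSparse}, (c) implies (a). By Proposition \ref{PEq}, (c) and (d) are equivalent, and the matrix of Proposition \ref{PSparse} violates both conditions in \eqref{SzBl}.
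\end{proof}

\begin{proof}[Proof of Theorem \ref{TCantor}]
Combine Proposition \ref{PCantor} with Theorems \ref{TGeo} and \ref{TMain}.
\end{proof}

\end{document}
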